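\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\op}{\operatorname}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\End}{\op{End}}
\newcommand{\rad}{\op{rad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bD}{\bar{\Delta}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\begin{document}
\title{Jantzen Filtration and Hard Lefschetz modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the Jantzen conjecture for Weyl modules, for every simple algebraic group of rank at least three in every sufficiently large characteristic, and for $SL_n$ with $n\geq 4$ as soon as $p>2n$. There are $p$-regular weights in the Jantzen region for which the layers of the Jantzen filtration are neither semisimple nor described by Kazhdan-Lusztig polynomials.
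\end{abstract}

\section{Introduction}

Jantzen attached filtrations both to Verma modules and to the Weyl modules of a reductive group in characteristic $p$. For Verma modules the layers are semisimple, and their composition multiplicities are coefficients of Kazhdan-Lusztig polynomials \cite{GJ,BB}. Soergel \cite{So08} deduced the corresponding formula for Andersen's filtration from the hard Lefschetz theorem. K\"ubel \cite{Ku} related the two filtrations, and Williamson \cite{Wi16} gave an algebraic proof for all dominant deformation directions. Analogues are known for quantum $\mathfrak{gl}_n$ at a root of unity \cite{Sh} and for graded affine Hecke algebras \cite{Ci}.

For Weyl modules the analogous conjecture was studied by Andersen \cite{An87}, see also \cite[II.C]{Ja}. It implies Lusztig's character formula, so it fails at the primes found in \cite{Wi17}. But for a given group Lusztig's formula fails at only finitely many primes \cite{AJS}, and to our knowledge no counterexample was known for large $p$. In this article we show that from rank three on there are counterexamples for \emph{all} large $p$.

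Let $G$ be simple and simply connected, with Coxeter number $h_G$ and highest coroot $\alpha_0^\vee$. The Jantzen region consists of the dominant weights $\lambda$ with
$$\langle\lambda+\rho,\alpha_0^\vee\rangle\leq p(p-h_G+2).$$
Write $J^i(\lambda)$ for the $i$-th layer of the Jantzen filtration of the Weyl module with highest weight $\lambda$. For $p$-regular $\lambda$ in the Jantzen region one expected the $J^i(\lambda)$ to be semisimple. One also expected, for $\lambda=w\cdot\lambda_0$ with $\lambda_0$ in the lowest alcove, that
\begin{equation}\label{KL}
\sum_i\,[J^i(w\cdot\lambda_0):L(x\cdot\lambda_0)]\;q^{(\ell(w)-\ell(x)-i)/2}
\end{equation}
is a parabolic inverse Kazhdan-Lusztig polynomial of the affine Weyl group. Our main theorem \ref{MT} gives weights for which some layer is not semisimple and for which \eqref{KL} is not even a polynomial in $q$. If the rank is large, such weights occur below $p^{1+\ep}$. So shrinking the region to any fixed power $p^{c}$ with $c>1$ does not repair the conjecture.

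For instance, take $SL_4$ and $p=11$, and write weights in terms of fundamental weights. The conjecture places $L(8,44,19)$ once in the first and once in the third layer of the Weyl module with highest weight $(9,46,20)$. In fact both copies lie in the second layer.

The reason is that the second $p$-adic digit of the highest weight acts as a deformation direction. Near its highest weight, the Weyl module for $p\gamma$ looks like a Verma module deformed along $\gamma$, with $p$ as deformation parameter. Theorem \ref{RED} makes this precise: the multiplicities in the layers are computed by the local intersection forms of Soergel bimodules, evaluated at $p\gamma$. Hard Lefschetz says that certain minors of these forms are nonzero at $\gamma$, whereas the conjecture needs them to be nonzero modulo $p$. Williamson \cite{Wi16} discovered, for $\mathfrak{sl}_4$ in characteristic zero, that such a minor can vanish in a regular non-dominant direction. That example is the closest forerunner of ours. We show that modulo $p$ the zero locus runs through the interior of the lowest alcove.

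Sections 3 and 4 carry this out for all root systems. Section 5 is independent of them. For $GL_n$ and every odd $p$ it identifies a family of layer multiplicities with the elementary divisors of a ring $\Z_p[u]/(X,Y)$, where $X,Y$ are explicit polynomials. Section 6 gives the counterpart for Verma modules in an arbitrary direction, and section 7 supplies the arithmetic needed to get below $p^{1+\ep}$.

Speyer and Williamson have announced counterexamples to Andersen's conjecture \cite{An97} on tilting characters, see \cite{MR} and compare \cite{Sp}. Ours are of another kind: for large $p$ all composition multiplicities of our Weyl modules are the predicted ones, and only the filtration goes wrong. We do not decide the case of rank two, and our examples say nothing about restricted weights.

\section{The Jantzen filtration}

\begin{para}\label{EXP}
Let $f:M\to N$ be an injective map between free modules of the same finite rank over a discrete valuation ring with uniformizer $\pi$. If its elementary divisors are $\pi^{i_1},\pi^{i_2},\ldots$ with $i_1\leq i_2\leq\ldots$, we call the $i_r$ the {\bf exponents} of $f$. Filter $M/\pi M$ by the images of the $f^{-1}(\pi^iN)$. Then the dimension of the $i$-th subquotient is the number of exponents equal to $i$.

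The sum $i_1+\ldots+i_r$ is the least valuation of an $r\times r$ minor of $f$. The largest exponent is minus the least valuation of an entry of $f^{-1}$. The exponents do not change if we add to $f$ a map divisible by a higher power of $\pi$ than $\det f$.
\end{para}

\begin{para}\label{FREE}
Let $G$ be a split reductive group over $\Z_p$. For dominant $\lambda$ let $\Delta(\lambda)$ and $\nabla(\lambda)$ be the Weyl module and the induced module over $\Z_p$. A bar denotes reduction modulo $p$, and $L(\lambda)$ is the simple head of $\bD(\lambda)$. Let $\op{can}:\Delta(\lambda)\to\nabla(\lambda)$ be the map which is the identity in weight $\lambda$. The filtration which \ref{EXP} attaches to it is the {\bf Jantzen filtration} $\bD(\lambda)^i$, and we put $J^i(\lambda)=\bD(\lambda)^i/\bD(\lambda)^{i+1}$.

Let $U^-$ be the Kostant form of the negative part of the enveloping algebra, over $\Z_p$. If $\beta=\sum\beta_i\alpha_i$ with $0\leq\beta_i\leq\langle\lambda,\alpha_i^\vee\rangle$ for all simple roots $\alpha_i$, then
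$$U^-_{-\beta}\longrightarrow\Delta(\lambda)_{\lambda-\beta}$$
is bijective. Indeed it is onto, and it is injective in characteristic zero. On such a weight space $\op{can}$ is given by the Shapovalov matrix $S_\beta(\lambda)$, whose entries are polynomials in $\lambda$ with rational coefficients.
\end{para}

\begin{definition}
Let $\lambda$ be dominant and $p$-regular. Consider the properties
\begin{enumerate}
\item[(J1)] All layers $J^i(\lambda)$ are semisimple.
\item[(J2)] If $L(w\cdot\lambda)$ occurs in $J^i(\lambda)$, for $w$ in the affine Weyl group acting by the $p$-dilated dot action, then $i\equiv\ell(w)\pmod 2$.
\end{enumerate}
We call $\lambda$ {\bf exceptional} if both of them fail. Note that (J2) says that only integral powers of $q$ appear in \eqref{KL}.
\end{definition}

\begin{theorem}\label{MT}
Let $G$ be simple and simply connected.
\begin{enumerate}
\item If $G$ has rank at least three, then for all sufficiently large $p$ the Jantzen region contains an exceptional weight of the form $p\gamma$.
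\item If $G=SL_n$ with $n\geq4$, then for every prime $p>2n$ the Jantzen region contains an exceptional weight.
\item Let $\ep>0$. If the rank of $G$ is large enough in terms of $\ep$, then for all sufficiently large $p$ there is an exceptional weight $\lambda$ with $\langle\lambda+\rho,\alpha_0^\vee\rangle<p^{1+\ep}$.
\end{enumerate}
\end{theorem}

\begin{para}
Here ``sufficiently large'' means larger than a bound depending on the root system, and in (3) also on $\ep$. The proof is in section 8. We first record two standard ways of transporting the filtration.
\end{para}

\begin{lemma}\label{LEVI}
Let $\lambda$ be dominant and $p$-regular for $G$. If it is exceptional for a standard Levi subgroup, then it is exceptional for $G$.
\end{lemma}
\begin{proof}
On modules with all weights $\leq\lambda$, take the sum of those weight spaces whose weight is congruent to $\lambda$ modulo the root lattice of the Levi subgroup. This functor is exact. By \cite[II.2.11, II.5.21]{Ja} it takes $\op{can}$ to the corresponding map for the Levi subgroup, and $L(\nu)$ to the simple module of highest weight $\nu$ or to zero. So it takes layers to layers and semisimple modules to semisimple modules. The parity of $\ell(w)$ is read off from the determinant of $w$, hence is the same for both groups.
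\end{proof}

\begin{lemma}\label{TRANS}
Let $\tilde\lambda$ be dominant and $p$-regular, and let $\lambda$ be a dominant weight in the upper closure of its alcove. Then the translation functor $T$ from $\tilde\lambda$ to $\lambda$ satisfies $TJ^i(\tilde\lambda)\cong J^i(\lambda)$, and it preserves semisimplicity.
\end{lemma}
\begin{proof}
The functor $T$ is defined and exact over $\Z_p$. It takes $\Delta(\tilde\lambda),\nabla(\tilde\lambda)$ to $\Delta(\lambda),\nabla(\lambda)$. Moreover $TL(w\cdot\tilde\lambda)$ is $L(w\cdot\lambda)$ if $w\cdot\lambda$ lies in the upper closure of the alcove of $w\cdot\tilde\lambda$, and is zero otherwise \cite[II.7.11, II.7.15]{Ja}. In particular $T(\op{can})$ is nonzero modulo $p$, so it is a unit multiple of $\op{can}$. The claim follows by exactness.
\end{proof}

\section{Local intersection forms}

\begin{para}\label{GX}
Let $\mathfrak g\supset\mathfrak h$ be the split semisimple Lie algebra over $\Q$ with the root system of $G$ and a Cartan subalgebra, and let $W$ be the Weyl group. Let $R=S(\mathfrak h)$, graded so that $\mathfrak h$ has degree two. For $x\in W$ let $B_x$ be the selfdual indecomposable Soergel bimodule. By \cite{So90,So07} the spaces of bimodule maps $\Hom(R,B_x)$ and $\Hom(B_x,R)$ are graded free over $R$. They have bases $\iota_1,\ldots,\iota_m$ and $\pi_1,\ldots,\pi_m$ in degrees $d_1\leq\ldots\leq d_m$, where
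$$\sum_r q^{(\ell(x)-d_r)/2}=P_{e,x}(q).$$
In particular $d_m=\ell(x)$ and $d_r\leq\ell(x)-2$ for $r<m$.

The {\bf local intersection form} is the matrix $\Gamma_x=(\pi_r\circ\iota_s)$. Its $(r,s)$ entry is a homogeneous polynomial function on $\mathfrak h^*$ of polynomial degree $(d_r+d_s)/2$. Once the coroots are inverted, $B_x$ splits into a sum of twisted copies of $R$ and the form becomes perfect. Hence $\det\Gamma_x$ is a nonzero rational multiple of a product of coroots.
\end{para}

\begin{para}
The next lemma is an instance of the relation between local intersection forms and equivariant multiplicities used in \cite{Wi16}. We include the proof.
\end{para}

\begin{lemma}\label{CORNER}
Let $s$ be a simple reflection with fundamental coweight $\varpi$, and let $x=w_0s$. Then up to a nonzero rational factor
$$(\Gamma_x^{-1})_{mm}=\frac{\varpi-w_0\varpi}{\prod_{\alpha>0}\alpha^\vee}.$$
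\end{lemma}
\begin{proof}
Let $K$ be the fraction field of $R$. Write the Demazure operator as $\partial_x=\sum_{y\in W}e_y\,y$ with $e_y\in K$. In the nil Hecke ring \cite{KK} one has
$$\partial_{w_0}=\frac{1}{\prod_{\alpha>0}\alpha^\vee}\sum_y(-1)^{\ell(y)}y,\qquad \partial_{w_0}\circ\varpi=(w_0\varpi)\,\partial_{w_0}+\partial_{w_0s}.$$
So the right hand side of the lemma is the coefficient $e_e$.

Choose a reduced expression $x=s_1\cdots s_k$. Let $B$ be the bimodule $R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_k}}R$, graded so that $c=1\otimes\cdots\otimes1$ has degree $-k$. Then $B_x$ is a summand of $B$, and it contains $c$, because $c$ spans the lowest degree and has a nonzero component on the graph of $x$. The formula
$$\tau(f_0\otimes\cdots\otimes f_k)=f_0\,\partial_{s_1}(f_1\,\partial_{s_2}(\cdots\partial_{s_k}(f_k)))$$
defines a left $R$-linear map $B\to R$ of degree $-k$. In $K\otimes_RB_x$ write $c=\sum_yc_y$ with $c_yf=y(f)c_y$ for $f\in R$. Then $\partial_x(f)=\tau(cf)=\sum_y\tau(c_y)\,y(f)$, whence $\tau(c_e)=e_e$. On the other hand
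$$c_e=\sum_{r,t}(\Gamma_x^{-1})_{rt}\;\pi_t(c)\,\iota_r(1).$$
The elements $\pi_t(c)$ and $\tau(\iota_r(1))$ of $R$ have degrees $d_t-k$ and $d_r-k$. They are constants for the index $m$ and vanish for all other indices. Thus $e_e$ is a rational multiple of $(\Gamma_x^{-1})_{mm}$, and the factor is nonzero since $e_e\neq0$.
\end{proof}

\begin{para}
Let $\hat R$ be the completion of $R$ at the origin. We use the principal block of the deformed category $\mathcal O$ over $\hat R$, as in \cite[sections 2 and 5]{So08}. It contains the deformed Verma module $\Delta=\Delta_{\hat R}(0)$, which is projective, its dual $\nabla$, and the projective covers $P_x$ of the simple modules $L_\Q(x\cdot0)$. Soergel's functor $\mathbb V$ is fully faithful on projectives and takes $\Delta$ to $\hat R$ and $P_x$ to the completion of $B_x$, see \cite{So90,So92,Fi}. With other conventions one gets $B_{x^{-1}}$, which has the same local intersection form.
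\end{para}

\begin{proposition}\label{SHAP}
Regard the Shapovalov matrix $S_\beta$ as a matrix over $R$. There are invertible matrices $A,A'$ over $\hat R$ such that $AS_\beta A'$ is block diagonal, with $\dim L_\Q(x\cdot0)_{-\beta}$ blocks equal to $\Gamma_x$ for each $x\in W$.
\end{proposition}
\begin{proof}
The matrix $S_\beta$ describes $\Delta\to\nabla$ on the deformed weight space of weight $-\beta$. Taking this weight space is an exact functor on the block. It is therefore represented by a projective, in which $P_x$ occurs $\dim L_\Q(x\cdot0)_{-\beta}$ times. No weight in the block exceeds $0$, so $\Hom(\Delta,P_x)$ is the zero weight space of $P_x$ and $\Hom(P_x,\nabla)$ is its dual. Thus $\Hom(P_x,\Delta)\to\Hom(P_x,\nabla)$ is the map given by the composition pairing of $\Hom(P_x,\Delta)$ with $\Hom(\Delta,P_x)$. Under $\mathbb V$ this pairing becomes $\Gamma_x$.
\end{proof}

\section{Reduction modulo $p$}

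\begin{theorem}\label{RED}
Let $p$ be sufficiently large for the root system, and let $\gamma$ be a dominant weight with $p\nmid\langle\gamma,\alpha^\vee\rangle$ for all roots $\alpha$. Then for all $x\in W$ and all $i$ the multiplicity
$$[J^i(p\gamma):L(p\gamma+x\cdot0)]$$
is the number of exponents of the matrix $\Gamma_x(p\gamma)$ over $\Z_p$ which are equal to $i$.
\end{theorem}
\begin{proof}
Let $\Pi$ be the finite set of all $\beta$ with $0\leq\beta\leq2\rho$ in the root order. It contains all $-x\cdot0$. Since $\gamma$ is strictly dominant and $p$ is large, \ref{FREE} applies to all $\lambda=p\gamma+x\cdot0$ and all $\beta\in\Pi$. We have $S_\beta(p\gamma+x\cdot0)\equiv S_\beta(x\cdot0)$ modulo $p$, and for large $p$ the latter matrix has the same rank over $\F_p$ as over $\Q$. Hence
\begin{equation}\label{SIMPLE}
\dim L(p\gamma+x\cdot0)_{p\gamma-\beta}=\dim L_\Q(x\cdot0)_{-\beta}\qquad(\beta\in\Pi).
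\end{equation}

Fix $\beta\in\Pi$ and let $\Gamma$ be the block diagonal matrix of \ref{SHAP}. Let $M$ exceed the polynomial degree of $\det\Gamma$. Truncating $A$ and $A'$, we obtain polynomial matrices with invertible constant terms such that $AS_\beta A'-\Gamma$ vanishes to order $M$ at the origin. None of this depends on $p$ or $\gamma$. So for large $p$ all coefficients are $p$-integral, $A(p\gamma)$ and $A'(p\gamma)$ are invertible over $\Z_p$, and
$$A(p\gamma)\,S_\beta(p\gamma)\,A'(p\gamma)\equiv\Gamma(p\gamma)\pmod{p^M}.$$
By \ref{GX} and our assumption on $\gamma$, the valuation of $\det\Gamma(p\gamma)$ is less than $M$. Thus $S_\beta(p\gamma)$ and $\Gamma(p\gamma)$ have the same exponents.

Let $m_i(x)$ be the number of exponents of $\Gamma_x(p\gamma)$ equal to $i$. Together with \eqref{SIMPLE} we have shown
$$\dim J^i(p\gamma)_{p\gamma-\beta}=\sum_xm_i(x)\,\dim L(p\gamma+x\cdot0)_{p\gamma-\beta}\qquad(\beta\in\Pi).$$
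By unitriangularity of characters these dimensions determine the multiplicities of all $L(p\gamma-\beta)$ with $\beta\in\Pi$.
\end{proof}

\begin{lemma}\label{CHAIN}
Under the assumptions of \ref{RED}, suppose that $p\gamma$ satisfies {\rm (J1)}. Then $L(p\gamma+x\cdot0)$ occurs in some layer $J^i(p\gamma)$ with $i\geq\ell(x)$.
\end{lemma}
\begin{proof}
Write $x=s_k\cdots s_1$ reduced and put $x_j=s_j\cdots s_1$. Let $\alpha$ be the simple root of $s_j$ and put $n_j=\langle x_{j-1}\rho,\alpha^\vee\rangle$, so that $0<n_j<p$. Starting from a highest weight vector $v_0$ of $\bD(p\gamma)$, define $v_j=f_\alpha^{n_j}v_{j-1}$. The usual $SL_2$ computation shows that $v_j$ is a highest weight vector of weight $p\gamma+x_j\cdot0$. It is nonzero, because the enveloping algebra over $\F_p$ is a domain and \ref{FREE} applies. So $v_j$ lies in the radical of the submodule generated by $v_{j-1}$. If the layers are semisimple, then the radical of a submodule of $\bD(p\gamma)^i$ lies in $\bD(p\gamma)^{i+1}$. Hence $v_k\in\bD(p\gamma)^k$.
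\end{proof}

\begin{corollary}\label{DIV}
Under the assumptions of \ref{RED}, suppose that for some fundamental coweight $\varpi$ the integer $\langle\gamma,\varpi-w_0\varpi\rangle$ is divisible by $p$ exactly once. Then $p\gamma$ is exceptional.
\end{corollary}
\begin{proof}
The weight $p\gamma$ is $p$-regular for $p\geq h_G$. Take $x=w_0s$ as in \ref{CORNER} and put $k=\ell(x)$. The $(r,t)$ entry of $\Gamma_x^{-1}$ is homogeneous of polynomial degree $-(d_r+d_t)/2$, and its denominator is a product of coroots. For $(r,t)\neq(m,m)$ its value at $p\gamma$ therefore has valuation at least $1-k$. By \ref{CORNER} the $(m,m)$ entry has valuation exactly $1-k$. So the largest exponent of $\Gamma_x(p\gamma)$ is $k-1$. By \ref{RED} the deepest layer containing $L(p\gamma+x\cdot0)$ is $J^{k-1}(p\gamma)$. This contradicts (J2), and by \ref{CHAIN} it also contradicts (J1).
\end{proof}

\begin{para}
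Let us explain the role of hard Lefschetz. Let $D_{x,j}$ be the principal minor of $\Gamma_x$ on the indices $r$ with $d_r\leq j$. The exponents of $\Gamma_x(p\gamma)$ are $d_1,\ldots,d_m$ if and only if all $D_{x,j}(\gamma)$ are units in $\Z_p$. Necessity follows from \ref{EXP}, since all other minors of the same size have higher degree. Sufficiency follows by block elimination.

In the same way, the local hard Lefschetz theorem \cite{Wi16} says that $D_{x,j}(\gamma)\neq0$ for strictly dominant $\gamma$. These values have bounded denominators and are of polynomial size in $\gamma$. So there is a $c>0$, depending on the root system, such that for large $p$ the multiplicities in \ref{RED} are the coefficients of $P_{e,x}$ whenever $\langle p\gamma,\alpha_0^\vee\rangle\leq p^{1+c}$. Counterexamples of this kind below $p^{1+\ep}$ therefore require the rank to grow as $\ep$ tends to zero.
\end{para}

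\section{An explicit formula for $GL_n$}

\begin{para}\label{SETUP}
Let $p$ be odd and $G=GL_n$, with $n=a+b$ and $a\geq b\geq1$. We describe a weight $\lambda$ by the numbers $l_t=\lambda_t-t+1$. Two weights are linked if and only if they have the same sum and the same multiset of residues $l_t$ modulo $p$. Given integers $\gamma_1>\ldots>\gamma_n$, define $\lambda$ by
$$l_i=p\gamma_i+1\quad(i\leq a),\qquad l_j=p\gamma_j\quad(j>a).$$
Put $\theta=\ep_1-\ep_n$ and $\mu=\lambda-\theta$, and consider the polynomials
$$X(u)=\prod_{j>a}(u-p\gamma_j),\qquad Y(u)=\prod_{i\leq a}(u-p\gamma_i).$$
Let $i_1\leq\ldots\leq i_b$ be the exponents of multiplication by $Y$ on $\Z_p[u]/(X)$, so that
$$\Z_p[u]/(X,Y)\cong\bigoplus_r\Z/p^{i_r}\Z.$$
\end{para}

\begin{theorem}\label{GLN}
The multiplicity $[J^i(\lambda):L(\mu)]$ is the number of $r$ with $i_r=i$. If all layers $J^i(\lambda)$ are semisimple, then $i_{r+1}\geq i_r+2$ for all $r<b$.
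\end{theorem}

\begin{para}
The total multiplicity $b$ is a special case of a formula of Kleshchev \cite{Kl}. The functors below are those of \cite{CR}, and the trace computation goes back to Perelomov and Popov \cite{PP}.
\end{para}

\begin{proof}
\emph{Step 1: an exact functor.} Let $V$ be the natural module. For $M$ in the linkage class of $\lambda$, let $FM$ be the component of $M\otimes V$ in the linkage class of $\lambda+\ep_n$. Let $\Theta M$ be the component of $FM\otimes V^*$ in the linkage class of $\lambda$. Adjunction gives
\begin{equation}\label{ADJ}
\Hom(\Theta M,N)=\Hom(FM,FN)=\Hom(M,\Theta N).
\end{equation}
The module $Q=F\Delta(\lambda)$ has a Weyl filtration with highest weights $\lambda+\ep_j$ for $j>a$. The module $P=\Theta\Delta(\lambda)$ has one in which $\lambda$ occurs $b$ times and each $\lambda-\ep_i+\ep_j$ with $i\leq a<j$ occurs once.

Let $\mathcal C$ be the category of $G$-modules in the linkage class of $\lambda$ which are finitely generated over $\Z_p$ and have all weights $\leq\lambda$. For $M\in\mathcal C$ we claim that $\Theta M$ has no weight $>\lambda$. Otherwise there is a $\nu$ linked to $\lambda$ with $\lambda<\nu\leq\lambda+\theta$. The first nonzero coordinate of $\nu-\lambda$ is then $+1$ and the last one is $-1$. Only the residues $0$ and $1$ may occur, and $p$ is odd. So the first has index $>a$ and the last has index $\leq a$, which is absurd. It follows that
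$$H(M):=\Hom(P,M)=\Hom(\Delta(\lambda),\Theta M)=(\Theta M)_\lambda$$
is an exact functor on $\mathcal C$.

\emph{Step 2: the ring $\End(Q)$.} The operator $\Omega=\sum e_{st}\otimes e_{ts}$ on $\Delta(\lambda)\otimes V$ commutes with $G$. Over $\Q_p$ it acts by $l_t$ on the summand of highest weight $\lambda+\ep_t$. Let $u$ be its restriction to $Q$. Then $\Z_p[u]/(X)$ is a subring of finite index in $\End(Q)$, and we claim equality. If not, a nonzero polynomial over $\F_p$ of degree $<b$ in $\Omega$ kills $\bar Q$. Multiplying by $\prod_{i\leq a}(\Omega-l_i)$, we get a monic polynomial $g$ of some degree $r<n$ such that $g(\Omega)$ kills $\bD(\lambda)\otimes V$.

Let $v_\lambda$ be the highest weight vector and $v_1,\ldots,v_n$ the standard basis of $V$. We have $\Omega(w\otimes v_s)=\sum_te_{st}w\otimes v_t$. So the coefficient of $v_{n-r}$ in $g(\Omega)(v_\lambda\otimes v_n)$ is
$$e_{n-r+1,n-r}\cdots e_{n,n-1}\,v_\lambda$$
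plus products of fewer than $r$ lowering operators applied to $v_\lambda$. This is nonzero by \ref{FREE} and the Poincar\'e-Birkhoff-Witt theorem, a contradiction. Thus
$$H(\Delta(\lambda))=\End(Q)=\Z_p[u]/(X).$$

\emph{Step 3: the form.} Since $P$ has no weight $>\lambda$, the module $H(\nabla(\lambda))$ is dual to $P_\lambda=\Hom(\Delta(\lambda),P)$. So $H(\op{can})$ is given by the composition pairing
$$\Hom(P,\Delta(\lambda))\times\Hom(\Delta(\lambda),P)\longrightarrow\Z_p.$$
By \eqref{ADJ} this is the form on $\End(Q)$ which sends $(f,g)$ to the partial trace of $fg$ over $V$. The projection onto the summand of highest weight $\lambda+\ep_j$ has partial trace
\begin{equation}\label{TRACE}
\frac{\dim\Delta(\lambda+\ep_j)}{\dim\Delta(\lambda)}=\prod_{t\neq j}\frac{l_j-l_t+1}{l_j-l_t}=\frac{Y(l_j)}{X'(l_j)}\cdot\frac{X(l_j+1)}{Y(l_j-1)}.
\end{equation}
Now $X(u+1)$ and $Y(u-1)$ are units in the local ring $\Z_p[u]/(X)$, and the residue form $(f,g)\mapsto\sum_{j>a}f(l_j)g(l_j)/X'(l_j)$ on this ring is perfect. Hence $H(\op{can})$ has the exponents $i_1,\ldots,i_b$. By exactness, $\dim H(J^i(\lambda))$ is the number of $r$ with $i_r=i$.

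\emph{Step 4: $H$ counts copies of $L(\mu)$.} The dimension of $H(\bar\nabla(\nu))$ is the multiplicity of $\Delta(\nu)$ in $P$. So $H(L(\nu))$ vanishes unless $\nu=\lambda$ or $\nu=\lambda-\ep_i+\ep_j$ with $i\leq a<j$. Since $\mu$ is the lowest of these weights, $\dim H(L(\mu))=1$. As $a\geq b$, we have $Y\equiv0$ modulo $(p,X)$. So no exponent is zero and $H(L(\lambda))=0$.

Now let $\nu=\lambda-\ep_i+\ep_j\neq\mu$. Apply to the highest weight vector of $\bD(\nu)$ successively the simple lowering operators $f_{i-1},\ldots,f_1$ and then $f_j,\ldots,f_{n-1}$. At each step the current weight pairs to zero modulo $p$ with the coroot in question, so we again get a highest weight vector. The final one has weight $\mu$. It is nonzero by \ref{FREE}, because $\nu$ is strictly dominant. Thus $L(\mu)$ is a composition factor of $\bar\nabla(\nu)$. Since $\dim H(\bar\nabla(\nu))=1$, this forces $H(L(\nu))=0$.

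Hence $\dim H(M)=[M:L(\mu)]$ for $M\in\mathcal C$ killed by $p$, which proves the first assertion. We also see that $\bar P$ has simple head $L(\mu)$.

\emph{Step 5: semisimplicity.} The endomorphism $\tilde u$ of $\bar P$ induced by $u$ is nilpotent, so its image lies in $\rad\bar P$. Simple modules have no self-extensions \cite[II.2.12]{Ja}, so the image even lies in $\rad^2\bar P$. Composition with $\tilde u$ acts on $H(\bD(\lambda))=\F_p[u]/(u^b)$ as multiplication by $u$. The subspaces $H(\bD(\lambda)^i)$ are therefore ideals, and $i_r$ is the largest $i$ for which this ideal contains $u^{r-1}$. If all layers are semisimple, any map $\bar P\to\bD(\lambda)^i$ sends $\rad^2\bar P$ into $\bD(\lambda)^{i+2}$. This gives $i_{r+1}\geq i_r+2$.
\end{proof}

\begin{para}\label{HD}
Put $d=a-b+1$ and define integers $h_r=h_r(\gamma)$ by
$$\sum_{r\geq0}h_rz^r=\prod_{i\leq a}(1-\gamma_iz)\Big/\prod_{j>a}(1-\gamma_jz).$$
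For $p\geq n$ let $\tilde\lambda$ be the dominant $p$-regular weight whose sequence $(l_t)$ is
$$p\gamma+(b,b+1,\ldots,n-1,\;0,1,\ldots,b-1).$$
\end{para}

\begin{corollary}\label{CRIT}
Suppose that $p\geq n$, that $\gamma_1-\gamma_n<p$, and that $p$ divides $h_d(\gamma)$ exactly once. Then $\tilde\lambda$ is exceptional.
\end{corollary}
\begin{proof}
Expand $Y/X$ at infinity. In the basis $1,u,\ldots,u^{b-1}$ the residue form twisted by $Y$ then has the Hankel matrix
$$\bigl(p^{d+r+s}\,h_{d+r+s}\bigr)_{0\leq r,s<b}.$$
So $i_1=d+1$. The sum of the exponents is the valuation of the resultant of $X$ and $Y$, which is $ab=bd+b(b-1)$. If $i_{r+1}\geq i_r+2$ held for all $r$, the sum would be at least $b(d+1)+b(b-1)$. By \ref{GLN}, some layer $J^i(\lambda)$ is not semisimple.

The weight $\lambda$ lies in the upper closure of the alcove of $\tilde\lambda$, so by \ref{TRANS} property (J1) fails for $\tilde\lambda$. Likewise $\mu$ lies in the upper closure of the alcove of the weight $\tilde\mu$ with sequence
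$$p\gamma+(0,\;b,\ldots,n-2,\;1,\ldots,b-1,\;n-1).$$
Hence $L(\tilde\mu)$ occurs in $J^{d+1}(\tilde\lambda)$. The two rearrangements of $0,\ldots,n-1$ have $ab$ and $(a-1)(b-1)$ inversions. So $\tilde\mu=w\cdot\tilde\lambda$ with $\ell(w)\equiv a+b-1\equiv d$ modulo $2$, and (J2) fails as well.
\end{proof}

\begin{para}
For $a=b=2$ the jump can be seen by hand. The weight space $\Delta(\lambda)_\mu$ has the basis
$$f_1f_2f_3v_\lambda,\quad f_3f_2f_1v_\lambda,\quad f_1f_3f_2v_\lambda,\quad f_2f_1f_3v_\lambda.$$
Modulo $p$, the radical of the contravariant form is spanned by the difference of the first two vectors and by the third. On these two vectors the form is congruent modulo $p^2$ to the diagonal matrix with entries $-p(\gamma_1+\gamma_2-\gamma_3-\gamma_4)$ and $0$. So the first layer has no weight $\mu$ when $\gamma_1+\gamma_2-\gamma_3-\gamma_4=p$.
\end{para}

\section{Verma modules in an arbitrary direction}

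\begin{para}
This section is not needed for \ref{MT}. Take $\mathfrak{gl}_n(\C)$ and the weight $\lambda$ with $(l_t)=(1^a,0^b)$, where $a\geq b$. Deform its Verma module over $\C[[v]]$ to the highest weight $\lambda+v\gamma$, where $\gamma\in\C^n$ has distinct entries. Run the Euclidean algorithm on
$$y(t)=\prod_{i\leq a}(t-\gamma_i),\qquad x(t)=\prod_{j>a}(t-\gamma_j),$$
and let $b=n_0>n_1>\ldots>n_r=0$ be the degrees of $x$ and of the successive remainders.
\end{para}

\begin{theorem}
In the Jantzen filtration for the direction $\gamma$, the simple module $L(\lambda-\theta)$ occurs $n_{s-1}-n_s$ times in the layer $a+b-n_{s-1}-n_s$ for $s=1,\ldots,r$, and in no other layer.
\end{theorem}
\begin{proof}
The proof of \ref{GLN} applies in the deformed category $\mathcal O$, with $v$ in place of $p$ and Verma flags in place of Weyl filtrations. Only \eqref{TRACE} needs a comment. The partial trace of a power of $\Omega$ is a central element, and its eigenvalue is polynomial in the highest weight. So the product formula for the partial traces extends from dominant integral weights to all weights with distinct $l_t$.

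It remains to find the exponents of $Y=v^ay(u/v)$ on $\C[[v]][u]/(X)$, where $X=v^bx(u/v)$. Division gives $Y\equiv v^{a-n_1}Z$ modulo $X$. Here $Z$ is the homogenized first remainder, of degree $n_1$ in $u$ with invertible leading coefficient. The exponents of $Z$ modulo $X$ consist of $n_0-n_1$ zeros and the exponents of $X$ modulo $Z$, since both cokernels are $\C[[v]][u]/(X,Z)$. The formula follows by induction on $r$.
\end{proof}

\begin{para}
For $a=b$ and $x=t^b-1$, $y=t^b+1$, all $b$ copies lie in a single layer. By Step 5 above, that layer has Loewy length at least $2b-1=n-1$.

If instead we take $(l_t)=(0^b,1^a)$, the Verma module $\Delta$ is simple and $\Theta\Delta$ is tilting. The pairing which defines the Andersen filtration of \cite{So08} on $\Hom(\Delta,\Theta\Delta)$ is then the trace form of Step 3. So in an arbitrary regular direction this filtration is computed by the same algorithm.
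\end{para}

\section{Small solutions of a congruence}

\begin{proposition}\label{SMALL}
Let $d\geq3$, let $a-b+1=d$, and suppose $n=a+b\geq d^22^d$. Put $N=\lceil p^{1/(d-1)}\rceil$. For all sufficiently large $p$ there are integers $nN\geq\gamma_1>\ldots>\gamma_n>0$ such that $p$ divides $h_d(\gamma)$ exactly once.
\end{proposition}
\begin{proof}
Let $\gamma$ run through the $N^n$ integer points with $(n-t)N<\gamma_t\leq(n-t+1)N$ for all $t$. Implied constants depend only on $n$ and $d$. Put
$$q_r=\sum_{j>a}\gamma_j^r-\sum_{i\leq a}\gamma_i^r.$$
By Newton's identities, $dh_d-q_d$ depends only on $(q_1,\ldots,q_{d-1})$, and this vector takes $O(N^{d(d-1)/2})$ values.

Write $e(z)=\exp(2\pi\sqrt{-1}\,z)$ and let $c$ be prime to $p$. We split $\sum_\gamma e(c\,dh_d/p)$ according to the value of $(q_1,\ldots,q_{d-1})$, and detect each value by integrating over $(\xi_1,\ldots,\xi_{d-1})\in[0,1]^{d-1}$. Up to a factor of modulus one, the integrand is a product of $n$ sums of the form
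$$\sum_z e\bigl(\pm(cz^d/p+\xi_{d-1}z^{d-1}+\ldots+\xi_1z)\bigr),$$
each taken over $N$ consecutive integers. By Weyl's inequality \cite[Lemma 2.4]{Va} each of them is
$$O\Bigl(N^{1+2^{-d}}\,\bigl(p^{-1}+N^{-1}+pN^{-d}\bigr)^{2^{1-d}}\Bigr)=O\bigl(N^{1-2^{-d}}\bigr).$$
Since $n2^{-d}\geq d^2$, we get $\sum_\gamma e(c\,dh_d/p)=O(N^{n-d(d+1)/2})$. Averaging over all $c$ modulo $p$, the number of $\gamma$ with $p\mid h_d(\gamma)$ is
$$N^n/p+O\bigl(N^{n-d(d+1)/2}\bigr).$$
As $p\leq N^{d-1}$, this is positive for large $p$.

Finally, $h_d(\gamma)$ is the divided difference of $y(t)=\prod_{i\leq a}(t-\gamma_i)$ at the points $\gamma_{a+1},\ldots,\gamma_n$. It therefore equals $y^{(b-1)}(\xi)/(b-1)!$ for some real $\xi\leq\gamma_{a+1}$. All roots of $y^{(b-1)}$ are at least $\gamma_a$, so $h_d(\gamma)\neq0$. Since $h_d(\gamma)=O(N^d)=O(p^{3/2})$, it is not divisible by $p^2$.
\end{proof}

\section{Proof of the main theorem \ref{MT}}

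\begin{para}
We prove (1). The coweights $\varpi-w_0\varpi$, for $\varpi$ fundamental, are dominant and lie in the coroot lattice. They span as many rays as $-w_0$ has orbits on the simple roots. In rank at least three, there are at least two such rays if the root system is simply laced, and at least three otherwise. The number of dominant coroots is one in the first case and two in the second. So we may choose $\varpi$ such that $\varpi-w_0\varpi$ is not a multiple of a coroot.

Let $\eta=\sum c_j\alpha_j^\vee$ be the primitive vector of the coroot lattice on its ray, and write $\alpha_0^\vee=\sum m_j\alpha_j^\vee$. A nonzero dominant element of the coroot lattice which is $\leq\alpha_0^\vee$ is a weight of the adjoint representation of the dual Lie algebra, hence a coroot. Therefore $c_j>m_j$ for some $j$.

The $c_i$ have no common divisor, so we can choose integers $1\leq g_i\leq c_j$ for $i\neq j$ with $\sum_{i\neq j}c_ig_i\equiv p$ modulo $c_j$. Define $g_j$ by $\sum_ic_ig_i=p$, and let $\gamma$ be the weight with $\langle\gamma,\alpha_i^\vee\rangle=g_i$ for all $i$. For large $p$ it is strictly dominant and satisfies
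$$\langle\gamma,\eta\rangle=p,\qquad\langle\gamma,\alpha_0^\vee\rangle=\frac{m_j}{c_j}\,p+O(1)\leq p-h_G+1.$$
So $p\gamma$ lies in the Jantzen region, and $0<\langle\gamma,\alpha^\vee\rangle<p$ for all positive roots $\alpha$. By \ref{DIV} the weight $p\gamma$ is exceptional.
\end{para}

\begin{para}
We prove (2). Take $a=b=2$ and
$$\gamma=\Bigl(\frac{p+3}{2},\;\frac{p+1}{2},\;2,\;0\Bigr).$$
Then $d=1$ and $h_1(\gamma)=-p$. By \ref{CRIT} the weight of $GL_4$ with sequence $p\gamma+(2,3,0,1)$ is exceptional for every $p\geq5$. For $p=11$ this is the example in the introduction.

For $n>4$ append the entries $-1,-2,\ldots,4-n$ to the sequence. The resulting weight $\lambda$ is dominant and $p$-regular if $p\geq n$, and it is exceptional by \ref{LEVI}. Restricting from $GL_n$ to $SL_n$ changes nothing. For every $n\geq4$ we have
$$\langle\lambda+\rho,\alpha_0^\vee\rangle\leq\frac{p(p+3)}{2}+n-2,$$
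and this is at most $p(p-n+2)$ when $p\geq2n+1$.
\end{para}

\begin{para}
We prove (3). Choose $d\geq3$ with $1/(d-1)<\ep$, and then $a,b,n$ as in \ref{SMALL}. For large $p$, \ref{SMALL} and \ref{CRIT} give an exceptional weight $\tilde\lambda$ of $SL_n$ with
$$\langle\tilde\lambda+\rho,\theta^\vee\rangle=O\bigl(p^{1+1/(d-1)}\bigr).$$
If $G$ has rank at least $n$, it is of classical type and has a standard Levi subgroup of type $A_{n-1}$. Let $C$ exceed the number of positive roots of $G$. We extend $\tilde\lambda$ to a dominant weight $\lambda$ of $G$ by choosing the remaining coordinates of $\lambda+\rho$ in $\{1,\ldots,C\}$. For large $p$, each positive root outside the Levi subgroup makes at most a fraction $1/C$ of these choices $p$-singular. So some choice is $p$-regular, and it is exceptional by \ref{LEVI}. It satisfies $\langle\lambda+\rho,\alpha_0^\vee\rangle=O(p^{1+1/(d-1)})$, which is less than $p^{1+\ep}$ for large $p$. \qed
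\end{para}

\begin{thebibliography}{Wi17}

\bibitem[An87]{An87} H.~H. Andersen, \emph{Jantzen's filtrations of Weyl modules}, Math. Z. \textbf{194} (1987), 127--142.

\bibitem[An97]{An97} H.~H. Andersen, \emph{Filtrations and tilting modules}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 353--366.

\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen and W.~Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque \textbf{220} (1994).

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. \textbf{16} (1993), 1--50.

\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. \textbf{167} (2008), 245--298.

\bibitem[Ci]{Ci} D.~Ciubotaru, \emph{Jantzen filtrations for graded affine Hecke algebras}, arXiv:2609.03651.

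\bibitem[Fi]{Fi} P.~Fiebig, \emph{The combinatorics of category $\mathcal O$ over symmetrizable Kac-Moody algebras}, Transform. Groups \textbf{11} (2006), 29--49.

\bibitem[GJ]{GJ} O.~Gabber and A.~Joseph, \emph{Towards the Kazhdan-Lusztig conjecture}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 261--302.

\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kl]{Kl} A.~Kleshchev, \emph{On decomposition numbers and branching coefficients for symmetric and special linear groups}, Proc. London Math. Soc. \textbf{75} (1997), 497--558.

\bibitem[KK]{KK} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac-Moody group $G$}, Adv. Math. \textbf{62} (1986), 187--237.

\bibitem[K\"u]{Ku} J.~K\"ubel, \emph{From Jantzen to Andersen filtration via tilting equivalence}, Math. Scand. \textbf{110} (2012), 161--180.

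\bibitem[MR]{MR} \emph{Matrix recursion for exotic realizations}, preprint, arXiv:2612.14064.

\bibitem[PP]{PP} A.~M. Perelomov and V.~S. Popov, \emph{Casimir operators for semisimple Lie groups}, Math. USSR Izv. \textbf{2} (1968), 1313--1335.

\bibitem[Sh]{Sh} P.~Shan, \emph{Graded decomposition matrices of $v$-Schur algebras via Jantzen filtration}, Represent. Theory \textbf{16} (2012), 212--269.

\bibitem[So90]{So90} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990), 421--445.

\bibitem[So92]{So92} W.~Soergel, \emph{The combinatorics of Harish-Chandra bimodules}, J. Reine Angew. Math. \textbf{429} (1992), 49--74.

\bibitem[So07]{So07} W.~Soergel, \emph{Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu \textbf{6} (2007), 501--525.

\bibitem[So08]{So08} W.~Soergel, \emph{Andersen filtration and hard Lefschetz}, Geom. Funct. Anal. \textbf{17} (2008), 2066--2089.

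\bibitem[Sp]{Sp} L.~Speyer, \emph{The minimal counterexample to James's conjecture}, arXiv:2601.08218.

\bibitem[Va]{Va} R.~C. Vaughan, \emph{The Hardy-Littlewood method}, second edition, Cambridge University Press, 1997.

\bibitem[Wi16]{Wi16} G.~Williamson, \emph{Local Hodge theory of Soergel bimodules}, Acta Math. \textbf{217} (2016), 341--404.

\bibitem[Wi17]{Wi17} G.~Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. \textbf{30} (2017), 1023--1046.

\end{thebibliography}
\end{document}
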